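\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eo}{e_{\mathrm{orb}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{prop}[tw]{Proposition}
\newtheorem{cor}[tw]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[tw]{Example}
\newtheorem{notation}[tw]{Notation}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Planar curves homeomorphic to a surface of genus $g$]{Complex planar curves homeomorphic to a surface\\ of genus $g$ have at most $2g+10$ singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
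An irreducible complex planar curve with first Betti number $b$ has at most $b+10$ singular points other than nodes. In particular, a planar curve homeomorphic to a closed surface of genus $g$ has at most $2g+10$ singular points. Neither $2$ nor $10$ can be lowered. For $g=1$ the maximum is nine, and only duals of smooth cubics attain it. For large $g$ the maximum lies between $2g+6$ and $2g+8$.
\end{abstract}

\maketitle

\section{Main result}

We work over $\C$. A \emph{planar curve} is an irreducible reduced curve in $\P^2$.

A planar curve is a topological manifold exactly when it is \emph{cuspidal}, that is, when each of its singular points has one branch. Let $N(g)$ be the maximal number of singular points of a cuspidal planar curve of geometric genus $g$. Tono \cite{Ton} proved that $N(g)\leq (21g+17)/2$. For rational curves Palka \cite{Pal} lowered the bound from $8$ to $6$. Koras and Palka \cite{KP} then showed that $N(0)=4$ and that the only extremal curve is a quintic. In positive genus Tono's bound is the best we have found in the literature. Orevkov \cite{Ore} extended it to all planar curves: a curve with first Betti number $b$ has at most $(9b+3g+17)/2$ cusps.

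We extend the theorem of Koras and Palka to every genus and to arbitrary singularities. A \emph{node} means an ordinary double point. For a cuspidal curve $b=2g$.

\begin{tw}\label{thm:main}
Let $\bar E$ be a planar curve with first Betti number $b$, and let $c$ be the number of its singular points other than nodes. Then:
\begin{enumerate}
\item[(a)] $c\leq b+10$;
\item[(b)] $c\leq \frac32b+6$, with equality if and only if $\bar E$ is the dual of a smooth cubic.
\end{enumerate}
\end{tw}

The next result shows that both the coefficient of $b$ and the constant in (a) are optimal, already for cuspidal curves.

\begin{tw}\label{thm:N}\
\begin{enumerate}
\item[(a)] For every $g$ we have $2g+3\leq N(g)\leq 2g+10$. Moreover, $N(1)=9$ and $N(15)=40$.
\item[(b)] For all sufficiently large $g$ we have $2g+6\leq N(g)\leq 2g+8$. The upper bound holds for $g\geq 5400$.
\end{enumerate}
\end{tw}

Theorem \ref{thm:main}(b) and \cite[Theorem 1.1]{KP} combine into one statement.

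\begin{cor}
A planar curve homeomorphic to a closed surface of genus $g$ has at most $5g+4$ singular points. Equality holds exactly for the rational quintic with four cusps and for the duals of smooth cubics.
\end{cor}

Here the case $g=0$ is quoted from \cite{KP}; our argument alone gives $N(0)\leq5$. We do not decide which of the three values in Theorem \ref{thm:N}(b) occur.

\smallskip
Bounds on the number of ordinary cusps in terms of the degree go back to the Pl\"ucker formulas. Stronger ones were derived from inequalities of Bogomolov--Miyaoka--Yau type, notably by Hirzebruch \cite{Hirz} and Langer \cite{Lan}. Langer works with the pair $(\P^2,\alpha\bar E)$, which has to be log canonical. For curves with one place at infinity, bounds in terms of the genus were obtained by Borodzik \cite{Bor}.

Our proof joins Langer's inequality with an idea from \cite{Pal,KP}, namely to run the minimal model program on a resolution with a fractional boundary. In those articles all components of the boundary have coefficient $\frac12$. We give coefficient $1$ to the exceptional curves and a variable coefficient $\alpha\in[\frac16,\frac12]$ to the proper transform of $\bar E$. Then every curve of $\P^2$ contracted by the program lands on the reduced part of the boundary, and its contraction can only improve the resulting inequality (Proposition \ref{prop:main}). Hence no classification of the singular points is needed.

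\section{Preliminaries}

We put $t_+=\max(t,0)$. The topological Euler characteristic is denoted by $e$. For a constructible function $w$ on a variety $U$ we put $\int_Uw=\sum_t t\cdot e(w^{-1}(t))$. A \emph{boundary} is a $\Q$-divisor with coefficients in $[0,1]$. For singularities of pairs (lc, dlt, plt, klt) and adjunction see \cite{Kol}. For the minimal model program and abundance on surfaces see \cite{Fuj}.

Let $\bar E$ be a planar curve of degree $d$ and genus $g$. For a singular point $q$ let $m_q$, $r_q$, $\delta_q$ and $\mu_q=2\delta_q-r_q+1$ be its multiplicity, number of branches, delta invariant and Milnor number. We have $b=2g+\sum_q(r_q-1)$ and $e(\bar E)=2-b$. The genus formula reads
\begin{equation}\label{eq:genus}
(d-1)(d-2)=b+\sum_q\mu_q.
\end{equation}
The points with $\mu_q=1,2,3$ are nodes, ordinary cusps and tacnodes, respectively. Recall that $(\P^2,\alpha\bar E)$ is klt at $q$ if $\alpha m_q<1$, is lc at $q$ if $\alpha m_q\leq1$, and is not klt at $q$ if $\alpha m_q\geq2$.

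For a normal surface $Y$ with a boundary $\Delta$, Langer defined local orbifold Euler numbers $\eo(y;Y,\Delta)$, which depend only on the analytic germ of the pair. At a smooth point of $Y$ the number is $1$ off $\Delta$, and it is $1-a$ at a smooth point of the support of $\Delta$ with coefficient $a$. For projective $Y$ one puts $\eo(Y,\Delta)=\int_Y\eo(\,\cdot\,;Y,\Delta)$. We quote \cite{Lan} with the numbering of the arXiv version.

\begin{prop}[Langer]\label{prop:Langer}\
\begin{enumerate}
\item[(a)] (Lemma 7.1) If $p\colon(Y',\Delta',y')\to(Y,\Delta,y)$ is a finite map of germs with boundaries and $K_{Y'}+\Delta'=p^*(K_Y+\Delta)$, then $\eo(y';Y',\Delta')=\deg p\cdot\eo(y;Y,\Delta)$.
\item[(b)] (Property (0.2.3)) If $(\C^2,\Delta)$ is lc at $0$, then $\eo(0;\C^2,\Delta)\leq(1-\frac12\mult_0\Delta)^2$.
\item[(c)] (Section 8) For $C=\{y^2=x^k\}$, where $k\geq2$, and for $0\leq\alpha\leq\frac12$,
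\begin{equation}\label{eq:Ak}
\eo(0;\C^2,\alpha C)=1-2\alpha+\tfrac1{2k}\bigl(1-k(\tfrac12-\alpha)\bigr)_+^2.
\end{equation}
\item[(d)] (Theorem 0.1) If $(Y,\Delta)$ is projective and lc and a multiple of $K_Y+\Delta$ is effective, then $(K_Y+\Delta)^2\leq3\eo(Y,\Delta)$.
\end{enumerate}
\end{prop}

Formula \eqref{eq:Ak} is Langer's formula for three concurrent lines with coefficients $1-\frac1k$, $\frac12$, $\alpha$, pulled back by $(x,y)\mapsto(x^k,y^2)$.

\begin{lem}\label{lem:zero}
If $(Y,\Delta)$ is dlt and $y\in\lfloor\Delta\rfloor$, then $\eo(y;Y,\Delta)\leq0$.
\end{lem}

\begin{proof}
The germ of $Y$ with a branch of $\lfloor\Delta\rfloor$ is a quotient of $(\C^2,\{x=0\})$ by a cyclic group acting freely off the origin. By Proposition \ref{prop:Langer}(a) we may assume that the group is trivial. The map $(x,z)\mapsto(x^n,z)$ pulls $K+\Delta$ back to $K+\Delta_n$, where $\Delta_n$ is an lc boundary. By Proposition \ref{prop:Langer}(a),(b) we get $n\cdot\eo(y;Y,\Delta)\leq1$ for every $n$.
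\end{proof}

The next lemma is a version for fractional boundaries of an inequality of Keel and McKernan \cite{KM}. We claim no novelty for it, but we include a proof.

\begin{lem}\label{lem:dP}
Let $(Y,\Delta)$ be a projective $\Q$-factorial lc surface with $\rho(Y)=1$ and $-(K_Y+\Delta)$ ample. Then $\eo(Y,\Delta)\geq0$.
\end{lem}

\begin{proof}
Let $p\colon Z\to Y$ be a normal Galois cover on which the pull-back $\mathcal E$ of the sheaf of $1$-forms with logarithmic poles along $\Delta$ is defined \cite[Sections 2, 3]{Lan}. This is a Galois-invariant reflexive sheaf of rank $2$ with $c_1=-H$, where $H=-p^*(K_Y+\Delta)$ is ample. It has $c_2=\deg p\cdot\eo(Y,\Delta)$, and it has no big reflexive subsheaf of rank one \cite[Theorems 3.6, 4.11]{Lan}. Let $\mathcal S_n$ be the reflexive hull of $S^{2n}\mathcal E(-nc_1)$. The definition of $c_2$ in \cite[1.3, 1.7]{Lan}, Riemann--Roch on a resolution and Serre duality give
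\begin{equation}\label{eq:RR}
h^0(\mathcal S_n)+h^0(\mathcal S_n(K_Z))\geq\chi(\mathcal S_n)\geq\tfrac13(H^2-4c_2)n^3+o(n^3).
\end{equation}

Suppose that $c_2<0$. If $\mathcal E$ is $H$-semistable, then on a general curve in a fixed large multiple of $H$ all $\mathcal S_n$ are semistable of degree $0$. The left side of \eqref{eq:RR} is then $O(n)$, which is impossible.

So $\mathcal E$ has a maximal destabilizing subsheaf $\mathcal O(L)$. It is Galois-invariant and $\rho(Y)=1$, so $L\equiv tH$ with $2t+1>0$. The sheaf $\mathcal S_n$ has a filtration whose quotients embed in $\mathcal O(i(2L-c_1))$, $|i|\leq n$. Hence the left side of \eqref{eq:RR} is at most $\frac13(2t+1)^2H^2n^3+o(n^3)$. Since $c_2<0$, we get $t>0$. Then $L$ is big, a contradiction.
\end{proof}

\begin{lem}\label{lem:psef}
Let $F$ be a fiber of a $\P^1$-fibration of a smooth projective rational surface $X$. If $\Delta$ is a boundary with $\Delta\cdot F\geq2$, then $K_X+\Delta+2F$ is pseudo-effective.
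\end{lem}

\begin{proof}
Decreasing $\Delta$, we may assume that it is horizontal and that $\Delta\cdot F=2$. Since $K_X\cdot F=-2$, the multiplicities of the $(-1)$-curves in a singular fiber add up to at least $2$. So one of these curves, $L$, has $\Delta\cdot L\leq1$. The divisor $K_X+\Delta$ exceeds the pull-back of its image under the contraction of $L$ by $(1-\Delta\cdot L)L\geq0$. By induction we may assume that $X$ is a Hirzebruch surface. Let $\Sigma$ be a section with $\Sigma^2\leq0$. Then $K_X+\Delta\equiv tF$, where $t=(K_X+\Delta)\cdot\Sigma\geq(K_X+\Sigma)\cdot\Sigma=-2$.
\end{proof}

\section{Minimal models}\label{sec:mmp}

From now on $\bar E$ is a planar curve with at least two singular points.

\begin{notation}
Let $X\to\P^2$ be the minimal resolution for which the total transform of $\bar E$ has simple normal crossings. Let $E\subseteq X$ be the proper transform of $\bar E$. Let $Q_q$ be the reduced exceptional divisor over a singular point $q$, and let $Q=\sum_qQ_q$. Denote by $\lambda$ the log canonical threshold of $(\P^2,\bar E)$ and put $\eta=c-b$. For a rational number $\alpha\in[\frac16,\frac12]$ put
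$$\eps=\alpha-\tfrac16,\qquad\theta=1-2\alpha+\tfrac32\eps^2,\qquad v(\alpha)=\vol(K_X+Q+\alpha E).$$
\end{notation}

The function $v$ is non-decreasing. For $\alpha\leq\lambda$ the divisor $K_X+Q+\alpha E$ is the pull-back of $K_{\P^2}+\alpha\bar E$ plus an effective exceptional divisor, so
\begin{equation}\label{eq:vol}
v(\alpha)=(\alpha d-3)_+^2\quad\text{for }\alpha\leq\lambda.
\end{equation}

Let $\psi\colon X\to Y$ be a run of the minimal model program for $(X,Q+\alpha E)$. Put $Q_Y=\psi_*Q$, $E_Y=\psi_*E$ and $P=K_Y+Q_Y+\alpha E_Y$. The pair $(Y,Q_Y+\alpha E_Y)$ is $\Q$-factorial and dlt, and one of the following holds:
\begin{enumerate}
\item[(I)] $P$ is nef, hence semiample, and $v(\alpha)=P^2$;
\item[(II)] $\rho(Y)=1$, $-P$ is ample and $v(\alpha)=0$;
\item[(III)] $X$ has a $\P^1$-fibration whose fiber $F$ satisfies $(Q+\alpha E)\cdot F<2$, and $v(\alpha)=0$.
\end{enumerate}

\begin{lem}\label{lem:fibration}
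Every $\P^1$-fibration of $X$ has $Q\cdot F\geq1$. In case (III) we have $\eta\leq2k-1$, where $k=E\cdot F<1/\alpha$.
\end{lem}

\begin{proof}
If $Q\cdot F=0$, then the image of a general fiber in $\P^2$ has self-intersection $0$, which is impossible. So in case (III) we have $Q\cdot F=1$ and $\alpha k<1$. Exactly one divisor $Q_{q_0}$ has a horizontal component, and the fibration descends to the smooth surface obtained by contracting all other $Q_q$. There the image of $E$ is singular, hence horizontal. Every cusp other than $q_0$ is a ramification point of the induced map $E\to\P^1$. By the Hurwitz formula there are at most $2g-2+2k$ of them. At most $b-2g$ points have more than one branch. Thus $c\leq b+2k-1$.
\end{proof}

We call a singular point $q$ \emph{persistent} if $\psi$ does not contract the whole of $Q_q$. Let $X'$ be the smooth surface obtained from $X$ by contracting $Q_q$ for all non-persistent $q$. Let $Q',E'\subseteq X'$ be the direct images of $Q,E$. Then $\psi$ factors through a morphism $\varphi\colon X'\to Y$. We identify $X'\setminus Q'$ with the complement of the persistent points in $\P^2$.

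\begin{lem}\label{lem:T}
Let $T$ be a one-dimensional fiber of $\varphi$, taken with reduced structure. Let $\ell_T$ be the number of its components not contained in $Q'$. Then:
\begin{enumerate}
\item[(a)] the point $y=\varphi(T)$ lies on $Q_Y$;
\item[(b)] $e(T\setminus Q')=\ell_T$;
\item[(c)] $E'\not\subseteq T$ and $\alpha\, T\cdot E'<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Every connected component of $T\cap Q'$ meets the proper transform of $Q_Y$. Indeed, otherwise it contains all components of $Q'$ which it meets, so it is a connected component of $Q'$ contracted by $\varphi$. By definition there is no such component.

(a) If $y\notin Q_Y$, then $T\cap Q'=\emptyset$. So $T$ is a contractible curve in $\P^2$, which is impossible.

(b) The program strictly increases the discrepancies of all divisors over $y$, so the pair is plt at $y$. Hence $(Y,Q_Y)$ is locally the quotient of $(\C^2,\{x=0\})$ by a cyclic group of some order $n\geq1$ acting freely off the origin. It follows that $T$ is a tree of smooth rational curves and that the proper transform of $Q_Y$ meets it in one point. By the first paragraph $T\cap Q'$ is connected, so it is a point or a subtree of $T$. A tree of $i$ rational curves has Euler characteristic $i+1$, which gives (b).

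(c) If $E'\subseteq T$, then $E'$ is smooth, so all singular points are persistent. Then $T$ meets at least two connected components of $Q'$, although $T\cap Q'$ is connected. Thus $E'\not\subseteq T$.

On the above cover $\C^2$ the preimage of $E_Y$ meets $\{x=0\}$ with multiplicity $n(Q_Y\cdot E_Y)_y$. The pair is plt, so adjunction gives $\alpha n(Q_Y\cdot E_Y)_y<1$. Near $y$ the divisor $nQ_Y$ is Cartier, so $\varphi^*(nQ_Y)\geq T$ near $T$. The projection formula now gives $T\cdot E'\leq n(Q_Y\cdot E_Y)_y$.
\end{proof}

By (a), $\varphi$ is an isomorphism over $Y\setminus Q_Y$, and
\begin{equation}\label{eq:decomp}
X'\setminus Q'=(Y\setminus Q_Y)\sqcup\bigsqcup_T(T\setminus Q').
\end{equation}
The pair $(\P^2,\alpha\bar E)$ is klt at every non-persistent point $q$. For $q\in Y\setminus Q_Y$ this is clear, and for $q\in T$ we have $\alpha m_q<1$ by (c).

We define a function $w$ on $\P^2$. It is $1$ off $\bar E$, it is $1-\alpha$ at smooth points of $\bar E$, and it is $0$ at persistent points. At a non-persistent singular point $q$ it is given by \eqref{eq:Ak} if $m_q=2$, and by $(1-\frac12\alpha m_q)^2$ if $m_q\geq3$. Note that $w\geq1-\alpha\mult\bar E$ away from the persistent points. For a singular point $q$ put
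$$\xi(q)=\begin{cases}1-\alpha-w(q)&\text{if $q$ is a node,}\\ \theta-w(q)&\text{otherwise.}\end{cases}$$
The right side of \eqref{eq:Ak} equals $(1-\alpha)^2$ for $k=2$ and $\theta$ for $k=3$. Its last summand strictly decreases with $k$ until it vanishes. Also, $(1-\frac32\alpha)^2<\theta\leq1-\alpha$. Therefore:
\begin{itemize}
\item $\xi(q)\geq0$ for all $q$, and $\xi(q)\geq\theta$ for persistent $q$;
\item if $\eps>0$ and $\xi(q)=0$, then $q$ is an ordinary cusp.
\end{itemize}
Finally, we put
$$\tau=\sum_{T:\ \ell_T\geq1}(\ell_T-\alpha\,T\cdot E').$$
By Lemma \ref{lem:T}(c) every summand is positive.

\begin{prop}\label{prop:main}
In cases (I) and (II) we have
\begin{equation}\label{eq:main}
v(\alpha)+3\tau+3\sum_q\xi(q)\leq9-6\alpha-3\alpha\eta+\tfrac92\eps^2c.
\end{equation}
If moreover $(\P^2,\alpha\bar E)$ is not klt at a point $q_0$, then
\begin{equation}\label{eq:main2}
v(\alpha)+3\tau+3\sum_{q\neq q_0}\xi(q)\leq6-3\alpha\eta+\tfrac92\eps^2(c-1).
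\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:Langer}(d) and Lemma \ref{lem:dP} we have $\frac13v(\alpha)\leq\eo(Y,Q_Y+\alpha E_Y)$. By Lemma \ref{lem:zero} and Proposition \ref{prop:Langer}(b),(c), the latter number is at most $\int_{Y\setminus Q_Y}w$. For every $T$ with $\ell_T\geq1$, Lemma \ref{lem:T} gives
$$\int_{T\setminus Q'}w\geq\ell_T-\alpha\sum_{p\in T\setminus Q'}\mult_pE'\geq\ell_T-\alpha\,T\cdot E'.$$
So \eqref{eq:decomp} yields $\frac13v(\alpha)+\tau\leq\int_{\P^2}w$. Since $e(\bar E)=2-b$, we have
$$\int_{\P^2}w=3+\alpha(b-2)-\sum_q(1-\alpha-w(q))=3-2\alpha-\alpha\eta+\tfrac32\eps^2c-\sum_q\xi(q).$$
This proves \eqref{eq:main}. A non-klt point $q_0$ is persistent and is not a node, so $\xi(q_0)=\theta$. This gives \eqref{eq:main2}.
\end{proof}

\section{Bounds on the number of singular points}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take $\alpha=\frac12$. In case (III) Lemma \ref{lem:fibration} gives $c\leq b+1$. Otherwise \eqref{eq:main} gives
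$$v(\tfrac12)+3\sum_q\xi(q)\leq6+\tfrac32b-c.$$
Hence $c\leq\frac32b+6$.

Assume that equality holds. Then all singular points are ordinary cusps and $v(\frac12)=0$, so $d\leq6$ by \eqref{eq:vol}. By \eqref{eq:genus} we have $(d-1)(d-2)=4b+12$, so $(d,g,c)$ is $(5,0,6)$ or $(6,1,9)$. The dual curve has degree $d(d-1)-3c$. In the first case it would be a conic, which is absurd. In the second case it is a cubic of genus $1$, hence smooth. Conversely, the dual of a smooth cubic has nine ordinary cusps and no other singular points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Suppose that $\eta\geq11$. By Lemma \ref{lem:fibration}, case (III) occurs for no $\alpha\in[\frac16,\frac12]$, so Proposition \ref{prop:main} always applies. By \eqref{eq:genus},
\begin{equation}\label{eq:nu}
(d-1)(d-2)=3c-\eta+\nu,
\end{equation}
where $\nu\geq0$ is a sum to which each node contributes $1$ and each other singular point contributes $\mu_q-2$. We exclude all values of $\lambda$ in turn.

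\begin{claim}
$\lambda<\frac13$.
\end{claim}

Suppose that $\lambda\geq\frac13$ and take $\alpha=\frac13$. By \eqref{eq:vol}, \eqref{eq:main} and \eqref{eq:nu},
$$69\eta+3\nu+216\sum_q\xi(q)\leq504+3(d-1)(d-2)-8(d-9)_+^2.$$
The right side is at most $672$ for $d\leq9$, and it equals $772-5(d-13)(d-14)$ for $d\geq9$. Since $69\cdot11=759$, we get $\eta=11$ and
\begin{equation}\label{eq:13}
3\nu+216\sum_q\xi(q)+5(d-13)(d-14)\leq13.
\end{equation}
Here $\theta=\frac38$. We have $w(q)\leq\frac49$ for a node, $w(q)\leq\frac{25}{72}$ for a tacnode, and $w(q)\leq\frac{121}{360}$ if $\mu_q\geq4$. Such points contribute to $3\nu+216\sum\xi(q)$ at least $51$, $9$ and $\frac{72}5$, respectively. Thus all singular points are ordinary cusps, except for at most one tacnode.

If there is no tacnode, then \eqref{eq:nu} gives $(d-1)(d-2)\equiv1\pmod 3$, which is impossible. If there is one, then \eqref{eq:nu} gives $3\mid d$, so the left side of \eqref{eq:13} is at least $9+10$. This proves the claim.

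\smallskip
Fix a point $q_0$ at which the threshold $\lambda$ is attained, and put $n=c-1$. By Claim 1 we have $m_{q_0}\geq4$, so $\mu_{q_0}\geq9$ and $\nu\geq7$. Hence \eqref{eq:nu} gives $3n\leq(d-\frac32)^2+\eta-10$. If $\lambda\geq\frac16$, we substitute this into \eqref{eq:main2} for $\alpha=\lambda$. The resulting bound decreases with $\eta$, so
\begin{equation}\label{eq:lambda}
(\lambda d-3)_+^2\leq\tfrac12-33\eps+\tfrac32\eps^2\bigl((d-\tfrac32)^2+1\bigr),\qquad\text{where }\eps=\lambda-\tfrac16.
\end{equation}

\begin{claim}
$\lambda<\frac15$.
\end{claim}

Otherwise $\eps\in[\frac1{30},\frac16]$ in \eqref{eq:lambda}. Put $\sigma=\frac32\eps^2$, $u=d-\frac32$ and $a=3-\frac32\lambda\leq\frac{27}{10}$. Then $\lambda d-3=\lambda u-a$ and $\frac1{36}(1+9\eps)\leq\lambda^2-\sigma\leq\frac19$. The maximum of $\sigma u^2-(\lambda u-a)_+^2$ over real $u\geq0$ is $\sigma a^2/(\lambda^2-\sigma)$. So \eqref{eq:lambda} gives
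$$33\eps-\frac12\leq\frac{\sigma a^2}{\lambda^2-\sigma}+\sigma\leq\frac{8\sigma}{\lambda^2-\sigma}\leq\frac{432\eps^2}{1+9\eps}.$$
Equivalently, $270\eps^2-57\eps+1\geq0$. But this convex function is negative at $\frac1{30}$ and at $\frac16$, a contradiction.

\smallskip
We may now use \eqref{eq:main2} with $\alpha=\frac15$. It gives
\begin{equation}\label{eq:n}
n\geq120(\eta-10)+200\,v(\tfrac15)\geq120.
\end{equation}

\begin{claim}
$\lambda<\frac16$.
\end{claim}

Suppose that $\lambda\geq\frac16$. By \eqref{eq:nu} and \eqref{eq:n} we have $(d-1)(d-2)\geq352+600\,v(\frac15)$, so $d\geq21$. Then $v(\frac15)\geq v(\frac16)\geq\frac14$ by \eqref{eq:vol}, and the same inequality gives $d\geq24$. For $\eps=\lambda-\frac16<\frac1{30}$ we get $\frac d6-3\geq\max(1,\eps d)$. Therefore
$$(\lambda d-3)^2=(\tfrac d6-3+\eps d)^2\geq1+3\eps^2d^2,$$
contrary to \eqref{eq:lambda}. The claim follows.

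\smallskip
Now take $\alpha=\frac16+\eps$ with a rational $\eps\in(0,\frac2n]$. By \eqref{eq:n} we have $\eps\leq\frac1{60}$. The right side of \eqref{eq:main2} is at most $6-3\alpha\eta+9\eps$, which is negative for $\eta\geq12$. So $\eta=11$ and
\begin{equation}\label{eq:small}
v(\alpha)+3\tau+3\sum_{q\neq q_0}\xi(q)\leq\tfrac12-24\eps.
\end{equation}
Since $3\theta>1$, the point $q_0$ is the only persistent one. By Lemma \ref{lem:T}(c) we have $T\cdot E'\leq5$ for every $T$. If some $\ell_T$ were positive, we would get $3\tau\geq3(1-5\alpha)=\frac12-15\eps$, contradicting \eqref{eq:small}.

So $\psi$ contracts only components of $Q$. There is therefore a morphism $Y\to\P^2$ whose exceptional locus is $Q_Y\neq0$ and lies over $q_0$. In particular $\rho(Y)\geq2$, so we are in case (I). This holds for arbitrarily small $\eps$, hence $K_X+Q+\frac16E$ is pseudo-effective.

Fix $\eps=\frac2n$. Intersecting the nef divisor $P$ with the pseudo-effective divisor $P-\eps E_Y$ we get
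\begin{equation}\label{eq:PE}
P^2\geq\tfrac2nP\cdot E_Y.
\end{equation}
The divisor $P-\alpha E_Y=K_Y+Q_Y$ differs from the pull-back of $K_{\P^2}$ by an exceptional divisor, so its square is at most $9$. Since $P^2\geq0$ and $\alpha\geq\frac16$, this gives $E_Y^2\leq324+12P\cdot E_Y$. Hence
$$(K_Y+Q_Y+E_Y)\cdot E_Y=P\cdot E_Y+(1-\alpha)E_Y^2\leq270+11P\cdot E_Y.$$

By adjunction the left side equals $2g-2$ plus the degree of the different, an effective $\Q$-divisor on $E$. Over each singular point $q\neq q_0$ the different has degree $2\delta_q$. At each of the $r_{q_0}$ points over $q_0$ its coefficient is at least $1$. Indeed, this is so on the local smooth cover of $Y$, where the branch meets the preimage of $Q_Y$, and the property descends by the Hurwitz formula. As $b=n-10$, we obtain
$$(K_Y+Q_Y+E_Y)\cdot E_Y\geq b-1+\sum_{q\neq q_0}\mu_q\geq b-1+2n=3n-11.$$
Thus $11P\cdot E_Y\geq3n-281$. By \eqref{eq:small} and \eqref{eq:PE},
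$$\frac{2(3n-281)}{11n}\leq P^2\leq\frac12-\frac{48}n.$$
This means that $n\leq68$, which contradicts \eqref{eq:n}.
\end{proof}

\section{Cuspidal curves of large genus}

\begin{prop}\label{prop:large}
A cuspidal planar curve of genus $g\geq5400$ has at most $2g+8$ singular points.
\end{prop}

\begin{proof}\setcounter{claim}{0}
Suppose that $\eta\geq9$. We show that $\bar E$ has a cusp of multiplicity $d-5$ or $d-6$, and then we estimate $v(\alpha)$ directly.

\begin{claim}
$K_X+Q+\frac3{20}E$ is not pseudo-effective.
\end{claim}

Suppose it is, and take $\alpha=\frac16$. We are in case (I), and \eqref{eq:main} gives $P^2\leq\frac72$. The divisor $P-\frac1{60}E_Y$ is pseudo-effective, so $P\cdot E_Y\leq60P^2\leq210$. We also have $E_Y^2\leq60P\cdot E_Y$: this is trivial if $E_Y^2\leq0$, and otherwise $E_Y$ is nef. By adjunction
$$2g-2\leq P\cdot E_Y+\tfrac56E_Y^2\leq51\cdot210.$$
So $g\leq5356$, a contradiction.

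\begin{claim}
$X$ has a $\P^1$-fibration with $Q\cdot F=1$ and $k:=E\cdot F\leq6$.
\end{claim}

Run the minimal model program for $(X,\frac3{20}E)$. Since $g>0$, it does not contract $E$, so it contracts only $(-1)$-curves. By Claim 1 it ends with a Mori fiber space. This is not $\P^2$, because there the image of $E$ would have degree less than $20$. So $X$ has a $\P^1$-fibration with $k\leq13$.

Since $X$ is rational, $h^0(K_X+E)=g$. Each subtraction of a fiber lowers this number by at most $k-1\leq12$. As $g>12\cdot238$, the system $|K_X+E-238F|$ is non-empty. We have
$$K_X+Q+\tfrac3{20}E=\tfrac{119}{120}(K_X+Q+\tfrac17E+2F)+\tfrac1{120}(K_X+Q+E-238F).$$
By Claim 1 and Lemma \ref{lem:psef} we get $(Q+\frac17E)\cdot F<2$. Since $Q\cdot F\geq1$, the claim follows.

\smallskip
The fibration gives a pencil on $\P^2$ whose only base point is a cusp $q_0$. For $p\in\bar E$ let $i_p$ be the ramification index of $E\to\P^1$ at the point over $p$, and let $j=i_{q_0}$. For $p\neq q_0$ we have $i_p\geq\mult_p\bar E$. Put $a_p=i_p-2$ if $p$ is a cusp and $a_p=i_p-1$ otherwise, so that $a_p\geq0$. The Hurwitz formula reads
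\begin{equation}\label{eq:Hurwitz}
j-1+\sum_{p\neq q_0}a_p=2k-1-\eta\leq2k-10.
\end{equation}
Hence $(k,j)$ is one of $(5,1)$, $(6,1)$, $(6,2)$, $(6,3)$. Moreover, every cusp other than $q_0$ has multiplicity at most $2k-7-j$.

\begin{claim}
The pencil consists of lines.
\end{claim}

Let $X_0$ be obtained from $X$ by contracting $Q_q$ for all $q\neq q_0$. The Picard rank of $X_0$ exceeds the number of components of $Q_{q_0}$ by one. One of these components is a section and the others are vertical. No fiber is contained in $Q_{q_0}$, so counting ranks shows that every fiber has exactly one component outside $Q_{q_0}$. Thus the members of the pencil have irreducible supports.

Suppose that some member is multiple. At its points $p\in\bar E\setminus\{q_0\}$ we have $i_p\geq2\mult_p\bar E$, so $a_p\geq\frac12i_p$. These $i_p$ add up to at least $k-j$. Then the left side of \eqref{eq:Hurwitz} is at least $\frac12(k-1)>2k-10$, a contradiction. So all members are reduced and irreducible. The Picard group of $X_0$ is generated by the section and the components of fibers. Hence a member of the pencil generates the Picard group of $\P^2$, as claimed.

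\smallskip
Put $m=m_{q_0}=d-k$. By \eqref{eq:genus} we have $m\geq100$. In suitable affine coordinates centered at $q_0$, the coordinate functions have orders $m$ and $m+j$ on $E$. Let $Z\to\P^2$ be the weighted blow-up of $q_0$ with weights proportional to $(m,m+j)$, and let $B$ be its exceptional curve. Since $m\nmid m+j$, the surface $X$ dominates $Z$. The proper transform $E_Z$ of $\bar E$ meets $B$ only at a smooth point of $Z$, with multiplicity $\gcd(m,j)\leq j$.

Take $\alpha=\frac14$ if $(k,j)=(6,1)$, and $\alpha=\frac13$ otherwise. Then $\alpha j\leq1$ and $\alpha(2k-7-j)\leq1$. So $(Z,B+\alpha E_Z)$ is lc; along $B$ this follows by inversion of adjunction. Thus $v(\alpha)$ is the volume of $D=K_Z+B+\alpha E_Z$. We compute
$$D^2=(\alpha d-3)^2-\frac{(2m+j-\alpha m(m+j))^2}{m(m+j)}=V-\frac{j^2}{m(m+j)},$$
where $V=\alpha^2((2k-j)m+k^2)-2\alpha(m+3k-j)+5$. The values of $V$ in the table below show that $D^2>0$. Since $\alpha d>3$, the divisor $D$ is big. So we are in case (I), and $v(\alpha)\geq D^2>V-\frac1{100}$.

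On the other hand $\mu_{q_0}\geq(m-1)(m+j-1)$, so \eqref{eq:genus} gives
$$3(c-1)\leq(2k-1-j)m+(k-1)(k-2)+j-2+\eta.$$
We substitute this into \eqref{eq:main2}. The resulting bound decreases with $\eta$, and for $\eta=9$ it reads $v(\alpha)\leq V'$, with $V'$ as follows.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
(k,j)&(5,1)&(6,1)&(6,2)&(6,3)\\ \hline
V&\frac13m-\frac{14}9&\frac3{16}m-\frac54&\frac49m-\frac53&\frac13m-1\\ \hline
V'&\frac13m-\frac{13}6&\frac5{48}m-\frac{11}{24}&\frac38m-\frac{43}{24}&\frac13m-\frac74
\end{array}$$
In every case $V'<V-\frac1{100}$, a contradiction.
\end{proof}

\section{Curves with many cusps}

A reduced divisor in $\P^2$ whose singular points are all cusps is irreducible, because any two components would meet. We use this without further comment.

In the first example a triple cover turns tangencies into cusps, as in the constructions of Hirano \cite{Hira}. For earlier results in degree $12$ see \cite[Example 3.2]{Bon}. The quartic $f$ comes from Maschke's invariants of the Hessian group \cite{Mas}, restricted to a line, but the verification is direct.

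\begin{ex}[$c=2g+10$]\label{ex:12}
Put $S=x^3+y^3$, $A=3x^2y$, $B=3xy^2$, $M=4SA-3B^2$ and
$$f(t)=t^4+6Mt^2-32(S^3-A^3)t+12B(B^3+8S^3)-3M^2.$$
Let $\bar E\subseteq\P^2$ be given by the equation $f(z^3-3B)=0$, which has degree $12$. It does not pass through $[0:0:1]$.

The discriminant of $t^4+pt^2+qt+r$ is $(4I^3-J^2)/27$, where $I=p^2+12r$ and $J=72pr-27q^2-2p^3$. Using $A^3+B^3=3ABS$, we find for $f$ that
$$I=144B(B^3+8S^3),\qquad J=3456(B^6-20B^3S^3-8S^6).$$
So the discriminant is a non-zero constant times $S^3(S^3-B^3)^3$. For $s=x^3/y^3$ we have
$$S(S^3-B^3)=y^{12}(s+1)(s^3+3s^2-24s+1),$$
so this form has $12$ simple zeros on $\P^1$. At each of them $I\neq0$ and $S^3\neq A^3$. Hence $f$ has no triple root there and is not a square, so it has exactly one double root. It follows that the singular points of the curve $\Gamma=\{f=0\}\subseteq\P(1,1,3)$ are $12$ ordinary cusps.

Next we compute
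$$f(-3B)=144\,xy^2S^2(x^3+4y^3),\qquad f'(-3B)=32A^3-32S^3-144ABS.$$
The first form has four simple and four double zeros, and the second does not vanish at the double ones. So the section $t=-3B$ meets $\Gamma$ only at smooth points, transversally at four and with simple tangency at four. The curve $\bar E$ is the preimage of $\Gamma$ under the triple cover branched along this section. Its singular points are therefore $3\cdot12+4=40$ ordinary cusps, and its genus is $55-40=15$.
\end{ex}

\begin{ex}[$c=2g+3$]\label{ex:hyp}
Let $p(x)$ be a polynomial of degree $2g+2$ with simple roots. The affine curve $y^2=p(x)^3$ has genus $g$ and $2g+2$ cusps, cf.\ \cite[Remark 2]{Ore}. It has two places at infinity. Subtract from $y$ the polynomial part of its expansion in $x$ at the first place. In the new coordinates the first place becomes a smooth point $[1:0:0]$ of the projective closure. The second becomes a cusp of multiplicity $3g+2$ at $[0:1:0]$.
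\end{ex}

\begin{ex}[$c=2g+6$]\label{ex:G32}
Let $V$ be the space of polynomials $y^5+a_2y^3+a_3y^2+a_4y+a_5$. The Shephard--Todd group $G=G_{32}$ acts on $W=\C^4$ with $40$ mirrors, each fixed pointwise by a subgroup of order $3$. By the theorem of Orlik and Solomon \cite{OS}, it has the same discriminant as the symmetric group $S_5$. That is, the quotient map can be written as $\Pi\colon W\to V$, where $a_i\circ\Pi$ is homogeneous of degree $6i$ and the discriminant pulls back to the cube of the product of the equations of the mirrors. A point lying on exactly one mirror maps to a smooth point of the discriminant locus, that is, to a polynomial with one double and three simple roots.

The polynomial $f_0=y^5+xy+1$ defines a map $\C\to V$. Its discriminant $256x^5+3125$ has simple roots $x_1,\dots,x_5$. Let $\Gamma=\C\times_VW$ and let $z_0\colon\Gamma\to W$ be the projection. For every $G$-equivariant morphism $z\colon\Gamma\to W$, the map $\Pi\circ z$ descends to a polynomial $f_z\in\C[x][y]$.

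Such morphisms $z$ are the sections of a vector bundle of rank $4$ on $\C$. Away from the $x_i$, a local section is an arbitrary map to $W$. Near $x_i$ it has the form $(u(x),(x-x_i)^{1/3}u'(x))$, where $u$ takes values in a mirror and $u'$ is a scalar function. The bundle extends to a bundle $\mathcal M$ on $\P^1$ such that $H^0(\mathcal M(l))$ consists of the sections which are $O(|x|^l)$ at infinity.

Fix a large integer $l_0$, an integer $h\in\{0,\dots,19\}$ and $h$ further points of $\C$. For $l\gg0$ we can choose $z\in x^lz_0+H^0(\mathcal M(l-l_0))$ with prescribed jets at the $5+h$ points. We prescribe them so that:
\begin{itemize}
\item at each $x_i$ the point $u(x_i)$ lies on only one mirror and $u'$ has a double zero;
\item at each of the $h$ points $z$ meets exactly one mirror, with multiplicity $3$.
\end{itemize}
For $l\gg0$ the sections whose jets vanish at these points generate the $1$-jets at every other point of $\C$. Meeting two mirrors at a given point, or being tangent to one there, imposes two conditions. So a general such $z$ meets the mirrors elsewhere transversally and one at a time.

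The affine curve $\{f_z=0\}$ then has five cusps $y^2=x^7$, $h$ cusps $y^2=x^9$ and some number $n$ of ordinary cusps. At each of them the function $x$ has ramification index $2$. At all other points the curve is smooth and $x$ is unramified.

Since $l_0$ is large, the polynomial $x^{-30l}f_z(x,x^{6l}y)=\Pi(x^{-l}z)$ agrees with $f_0$ to high order at $x=\infty$. So the discriminant of $f_z$ has degree $120l+5$. Moreover, there are two places at infinity. At the first one $x$ has a simple pole and $y=O(|x|^{6l})$. At the second one $x$ and $y$ have poles of orders $4$ and $24l+1$. After the change of $y$ made in Example \ref{ex:hyp}, the projective closure is smooth at the first place and has a cusp at the second.

From $120l+5=35+9h+3n$ we get $n=40l-10-3h$. The Hurwitz formula gives $2g+8=3+(5+h+n)$. Hence $g=20l-5-h$ and $c=6+h+n=2g+6$. Every sufficiently large $g$ occurs in this way.
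\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:N}]
Part (a) follows from Theorem \ref{thm:main} and Examples \ref{ex:12} and \ref{ex:hyp}. Part (b) follows from Proposition \ref{prop:large} and Example \ref{ex:G32}.
\end{proof}

\end{document}
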